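# The immersion dimensions of complex and quaternionic projective spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\alpha(n)$ be the number of ones in the binary expansion of $n$. We prove that the immersion dimensions of $\mathbb CP^n$ and $\mathbb HP^n$ are $4n-2\alpha(n)+O(1)$ and $8n-2\alpha(n)+O(1)$. When $\alpha(n)$ is large, we determine them to within one, and in many cases exactly. The main step turns the paired obstructions of Davis, Dula, González and Mahowald into a lower bound on Adams filtration.

## 1. Introduction

Write $\operatorname{imm}(M)$ for the least dimension of a Euclidean space in which $M$ immerses, and put $\alpha=\alpha(n)$.

**Known lower bounds.** Sanderson and Schwarzenberger [SS] (see [D2, Theorem 1.3]) proved that $\mathbb CP^n$ does not immerse in $\mathbb R^{4n-2\alpha+\delta}$, where

$$
\delta=\begin{cases}0& n\text{ even},\ \alpha\equiv1\pmod 4,\\ 1& n\text{ even},\ \alpha\equiv2,3\pmod 4,\\ -1&\text{otherwise.}\end{cases}\tag{1.1}
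$$

Sigrist and Suter [SiS] found a further obstruction to immersions in $\mathbb R^{4n-2\alpha}$. Similar K-theoretic arguments show that $\mathbb HP^n$ does not immerse in $\mathbb R^{8n-2\alpha-3}$ [May, FS].

**Known upper bounds.** For $\alpha\le 8$, obstruction theory nearly attains (1.1), by work of Davis–Mahowald [DM1, DM2], Crabb [C2] and Davis [D2]. For large $\alpha$, the best results rest on Milgram's bilinear maps of 1967 [Mi]. They give $\operatorname{imm}(\mathbb HP^n)\le 8n-\alpha+O(1)$ and Mukherjee's bound $\operatorname{imm}(\mathbb CP^n)\le 4n-\alpha$, which improves by one for odd $n>1$ [Mu]. See [D2, §1] for a survey. The gap between the upper and lower bounds has therefore been about $\alpha$.

We reduce this gap to at most one for large $\alpha$.

**Theorem A.** *There is a constant $\alpha_0$ such that the following holds whenever $\alpha=\alpha(n)\ge\alpha_0$.*

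| $\alpha \bmod 4$ | 0 | 1 | 2 | 3 |
|---|---|---|---|---|
| $\operatorname{imm}(\mathbb CP^n)-(4n-2\alpha)$, $n$ even | 0 or 1 | 1 | 2 | 2 or 3 |
| $\operatorname{imm}(\mathbb CP^n)-(4n-2\alpha)$, $n$ odd | 0 or 1 | 0 or 1 | 0 or 1 | 0 or 1 |
| $\operatorname{imm}(\mathbb HP^n)-(8n-2\alpha)$ | 0 or 1 | −2 or −1 | −1 | 0 |

*Consequently, uniformly in all $n$,*
$$\operatorname{imm}(\mathbb CP^n)=4n-2\alpha(n)+O(1),\qquad \operatorname{imm}(\mathbb HP^n)=8n-2\alpha(n)+O(1).$$

The new content is the upper bounds. The hypothesis holds for a set of $n$ of density one. For these $n$, the theorem decides exactly which odd-dimensional Euclidean spaces admit an immersion. We do not compute $\alpha_0$, and we do not resolve the entries with two values.

There is also an explicit bound, which improves on Mukherjee's as soon as $\alpha\ge 11$.

**Theorem B.** *For every $n\ge1$, $\mathbb CP^n$ immerses in $\mathbb R^{4n-2\alpha+2\lfloor\log_2\alpha\rfloor+3}$.*

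**Corollary C.** *If $\alpha(n)>\alpha_0$, then $\mathbb RP^n$ immerses in $\mathbb R^{2n-2\alpha+4}$. If also $n\equiv 2,3\pmod 4$, it immerses in $\mathbb R^{2n-2\alpha+2}$.*

The previous general bounds for $\mathbb RP^n$ were $2n-\alpha+O(1)$ [Mi], with $2n-\alpha-5$ for $n=2^e-1$ [DDGM]. For $n=2^e-1$, Corollary C is within three of James's lower bound [J]. By [FTY], it also bounds the reduced topological complexity of $\mathbb RP^n$.

**Method.** Davis, Dula, González and Mahowald [DDGM] pass from a bundle $\theta$ to $2\theta$ using a cellular diagonal and compatible liftings. Interchanging the factors pairs off the obstructions, so their sum is even. Each doubling gains one dimension.

We apply this idea to the Adams tower of the stable Euler class. Each doubling now gains one Adams filtration (§3). This is worth two dimensions, because the Adams vanishing line has slope $1/2$, and Theorem B follows (§4). The obstruction then lies so close to the vanishing line that real K-theory detects it (§5). We compute it in §6.

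**Arithmetic.** Let $v$ be the 2-adic valuation. We use the subadditivity of $\alpha$ and the formula $v\binom{a+b}{a}=\alpha(a)+\alpha(b)-\alpha(a+b)$. Since $n+a=2a+(n-a)$, these give
$$
v\binom{n+a}{a}\ge\alpha(n)-\alpha(n-a)\qquad(0\le a\le n).\tag{1.2}
$$

## 2. The Adams filtration

Homology has mod 2 coefficients, and limits and colimits of spectra are homotopy limits and colimits. Let $S$ be the sphere spectrum, $H=H\mathbb F_2$, and $M=S/2$. For a spectrum $X$, put
$$X^\wedge=\operatorname{Tot}(H^{\wedge(\bullet+1)}\wedge X),\qquad A_tX=\operatorname{Tot}\,\tau_{\ge t}(H^{\wedge(\bullet+1)}\wedge X).$$

The tower $\cdots\to A_{t+1}X\to A_tX\to\cdots\to X^\wedge$ is the décalage of the Adams tower. When $X=X^\wedge$, the groups $\pi_iA_tX$ are the synthetic homotopy groups $\pi_{i,t}\nu X$ of [P]. For $X$ bounded below and of finite type, the image of $\pi_0A_hX$ in $\pi_0X^\wedge$ consists of the elements of Adams filtration at least $h$ [BHS, Corollary 9.21].

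We use five facts.

**(A1)** The functor $X\mapsto A_*X$ is lax symmetric monoidal, since it is a composite of such functors. Thus there are natural symmetric pairings $A_tX\wedge A_{t'}X'\to A_{t+t'}(X\wedge X')$ and a unit $S\to A_0S$. Each $x\in\pi_0X$ determines a class $[x]\in\pi_0A_0X$, compatibly with products.

**(A2)** The functor $A_t$ preserves cofibre sequences that are short exact in homology. Indeed, such a sequence is short exact on homotopy groups in each cosimplicial degree.

**(A3)** Multiplication by 2 on $A_tX$ factors through $A_{t+1}X\to A_tX$, naturally in $t$ and $X$. Indeed, $A_0S/A_1S=H$, so twice the unit lifts to $A_1S$.

**(A4)** Suppose $X$ has finite type, has cells only in dimensions $\ge-k$, and has zero $Sq^1$-homology. Then $\pi_0A_hX=0$ whenever $2h>k+2$.

To see this, note that $\pi_0(A_tX/A_{t+1}X)=\operatorname{Ext}^{t,t}_{\mathcal A}(H^*X,\mathbb F_2)$. This vanishes for $2t>k+2$ by Adams's vanishing theorem [A1, Theorem 2.1]. Finally, $A_hX=\lim_t A_hX/A_tX$, and these quotients have finite homotopy groups.

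**(A5)** Let $r\ge25$ and $Y=\Sigma^{-r}M$.

- (a) If $h\ge r/5+5$, then a class in $\pi_0A_hY$ that vanishes in $\pi_0L_{K(1)}Y$ already vanishes in $\pi_0A_{h-3}Y$.
- (b) If $h\le r/2$, then $\pi_1A_hY\to\pi_1L_{K(1)}Y$ is onto.

Fact (A5) is the $v_1$-banded vanishing line for the Moore spectrum. It goes back to Mahowald and was proved by Burklund, Hahn and Senger [BHS, Proposition 15.8]. The constants are Chang's [Ch, Theorem 2].

## 3. Paired obstructions raise Adams filtration

Let $(X,X')$ be a finite CW pair and $W$ a vector bundle over $X$. Write $\Gamma(X,X';W)$ for the spectrum of sections of the fibrewise spectrum $\Sigma^\infty S^W$ that are trivial over $X'$. Its $i$th homology group is $H^{\operatorname{rank}W-i}(X,X')$. The zero section defines the stable Euler class $e(W)\in\pi_0\Gamma(X;W)$, which is multiplicative in $W$.

From now on, $B$ is $\mathbb CP^n$ or $\mathbb HP^n$, and $d$ is 2 or 4 respectively. Let $\xi$ be the Hopf bundle over $B$, regarded as a complex bundle of real rank $d$.

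**Theorem 3.1.** *Let $X=B\times\mathbb CP^q$, and let $V$ be the complex tensor product of $\xi$ with the Hopf line bundle of $\mathbb CP^q$. Suppose that $2^h$ divides $\binom Na$ whenever $0\le a\le n$ and $0\le d(N-a)\le2q$. Then $e(NV)$ has Adams filtration at least $h$.*

### Step 1: compatible liftings

Write $Y^{<i}$ for the union of the cells of $Y$ of dimension less than $i$. Put
$$X_{a,b}=\big(B^{<da}\times\mathbb CP^q\big)\cup\big(B\times(\mathbb CP^q)^{<db}\big).$$
For a monomial $p=x^ay^b\tau^t$ in three formal variables, define
$$\mathcal E_N(p)=A_t\Gamma(X,X_{a,b};NV).$$
This is a functor on the poset of monomials, with a map $\mathcal E_N(p)\to\mathcal E_N(p')$ when $p'$ divides $p$.

An *ideal* will mean a set of monomials closed under taking multiples. For an ideal $J$, put $\mathcal E_N(J)=\operatorname{colim}_{p\in J}\mathcal E_N(p)$. On the principal ideal $(p)$, this gives $\mathcal E_N(p)$. Every chain in $J\cup J'$ lies in $J$ or in $J'$, so
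$$\mathcal E_N(J\cup J')\simeq\mathcal E_N(J)\cup_{\mathcal E_N(J\cap J')}\mathcal E_N(J').\tag{3.1}$$
The same holds for functors on pairs of monomials.

Let $J_N$ be the ideal generated by
$$g_{N,a}=x^ay^{N-a}\tau^{v\binom Na}\qquad(0\le a\le N).$$

**Claim.** *The class $[e(NV)]\in\pi_0\mathcal E_N(1)$ lifts to $\pi_0\mathcal E_N(J_N)$.*

The claim implies the theorem. Let $K$ be the ideal of monomials with $a>n$ or $db>2q$. The functor $\mathcal E_N$ vanishes on $K$, and by hypothesis $J_N\subset(\tau^h)\cup K$. By (3.1),
$$\mathcal E_N((\tau^h)\cup K)\simeq A_h\Gamma(X;NV).$$

For $N=1$, we have $J_1=(x)\cup(y)$. All cells of $X$ have even dimension. Hence (3.1), (A2) and Mayer–Vietoris give
$$\mathcal E_1(J_1)\simeq A_0\Gamma(X,X_{1,0}\cap X_{0,1};V).$$
The complex $X_{1,0}\cap X_{0,1}$ has dimension less than $d=\operatorname{rank}V$, so $e(V)$ vanishes on it. This proves the claim for $N=1$.

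### Step 2: products

Choose cellular approximations to the diagonals of $B$ and $\mathbb CP^q$, and let $\Delta':X\to X\times X$ be their product. Then
$$\Delta'(X_{a+a',b+b'})\subset (X_{a,b}\times X)\cup(X\times X_{a',b'}).\tag{3.2}$$
Lifting the homotopy from the diagonal gives a bundle map $(N+N')V\to NV\times N'V$ covering $\Delta'$. Pullback along this map, together with (A1), gives a natural transformation
$$\varphi:\mathcal E_N(p)\wedge\mathcal E_{N'}(p')\to\mathcal E_{N+N'}(pp').$$
It induces pairings $\mathcal E_N(J)\wedge\mathcal E_{N'}(J')\to\mathcal E_{N+N'}(JJ')$. These carry lifts of Euler classes to lifts of Euler classes.

Let $T$ denote the interchange of factors. When $N=N'$, we have
$$\varphi T\simeq\varphi\quad\text{as natural transformations.}\tag{3.3}$$

To prove (3.3), note first that the interchange automorphism of $NV\oplus NV$ is homotopic to the identity, because $U(2)$ is connected. Our bundle map and its composite with $T$ are therefore homotopic through bundle maps. The underlying homotopy from $\Delta'$ to $T\Delta'$ is a product of homotopies for $B$ and for $\mathbb CP^q$.

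By cellular approximation relative to the ends, and the covering homotopy property, we may take both of these homotopies to be cellular. A cellular homotopy raises dimension by at most one, and all cells have even dimension. Thus both homotopies preserve skeleta, and (3.2) holds at every time. This proves (3.3).

### Step 3: doubling

Let $N=2^j$, $J=J_N$ and $J'=J_{2N}$. For $0<a\le N$, we have $v\binom Na=j-v(a)$. If $0<a,a'<N$, then
$$v\binom{2N}{a+a'}\le1+\max\Big(v\binom Na,v\binom N{a'}\Big)\le v\binom Na+v\binom N{a'}.$$
Hence
$$g_{N,a}\,g_{N,a'}\in J'\qquad(0<a,a'<N).\tag{3.4}$$
Also $g_{2N,0}=y^{2N}$, and $g_{2N,a}=\tau y^Ng_{N,a}$ for $0<a\le N$. The symmetric identities hold with $x$ and $y$ exchanged. Together with (3.4), these give
$$\tau J^2\subset J'\subset J^2.$$

Put $C=\mathcal E_{2N}(J^2)/\mathcal E_{2N}(J')$. By (A3), multiplication by 2 on $C$ factors through the natural map
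$$\mathcal E_{2N}(\tau J^2)/\mathcal E_{2N}(\tau J')\to C.$$
This map is null because $\tau J^2\subset J'$. Thus $2\pi_0C=0$.

Suppose $\tilde e\in\pi_0\mathcal E_N(J)$ lifts $[e(NV)]$. To prove the claim for $2N$, it suffices to show that the image of $\varphi(\tilde e\wedge\tilde e)$ in $\pi_0C$ is divisible by 2.

Define three subsets of $J\times J$, each closed under taking multiples:
$$U=\{(p,p'):pp'\in J'\},$$
$$U_1=U\cup\{(p,p'):x^N\mid p\ \text{ or }\ y^N\mid p'\},\qquad U_2=TU_1.$$

By (3.4), $U_1\cup U_2=J\times J$. We also have $U_1\cap U_2=U$. To check this, there are two cases.

- If both $p$ and $p'$ are divisible by $x^N$, or both by $y^N$, then $pp'\in J'$.
- If one of them is divisible by $x^Ny^N$, the other is divisible by $x^N$, $y^N$ or $\tau$. Their product is then divisible by $x^{2N}$, $y^{2N}$ or $\tau x^Ny^N$, each of which lies in $J'$.

Put $\mathcal F(p,p')=\mathcal E_N(p)\wedge\mathcal E_N(p')$. By (3.1),
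$$Q:=\mathcal F(J\times J)/\mathcal F(U)\ \simeq\ \mathcal F(U_1)/\mathcal F(U)\ \vee\ \mathcal F(U_2)/\mathcal F(U),$$
and $T$ interchanges the summands. The image of $\tilde e\wedge\tilde e$ in $\pi_0Q$ is $T$-invariant, so it has the form $b+Tb$. The pairing induces $\varphi:Q\to C$. By (3.3),
$$\varphi(b+Tb)=2\varphi(b)=0.$$
The claim follows by induction for every power of 2.

### Step 4: arbitrary $N$

Write $N=\sum N_i$ as a sum of distinct powers of 2. Multiplying the lifts from Step 3 gives a lift to $\mathcal E_N(\prod J_{N_i})$. If $a=\sum a_i$ with $0\le a_i\le N_i$, then
$$v\binom Na=\alpha(a)+\alpha(N-a)-\alpha(N)\le\sum_i\big(\alpha(a_i)+\alpha(N_i-a_i)-1\big)=\sum_iv\binom{N_i}{a_i}.$$
Thus $\prod J_{N_i}\subset J_N$. This proves the claim and Theorem 3.1. ∎

## 4. The immersion obstruction

Write $\operatorname{gd}(E)$ for the least rank of a real bundle stably equivalent to $E$. By Hirsch's theorem [Hi], for $l\ge1$ the manifold $B$ immerses in $\mathbb R^{dn+l}$ if and only if its stable normal bundle has $\operatorname{gd}\le l$.

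The stable normal bundle of $\mathbb CP^n$ is $-(n+1)\xi$. That of $\mathbb HP^n$ is $\operatorname{ad}-(n+1)\xi$, where $\operatorname{ad}$ is the adjoint 3-plane bundle.

Let $L$ denote the real Hopf line bundle. We use the standard metastable criterion ([HH]; [C1, §2]). Suppose $E$ has rank $D\ge dn+2$, that $s=D-l\ge1$, and that $dn<2l-1$. Then the following are equivalent:

1. $\operatorname{gd}(E)\le l$.
2. There is a fibrewise odd map $B\times S^{s-1}\to S(E)$.
3. $e(E\otimes L)=0$ over $B\times\mathbb RP^{s-1}$.

**Passing to a positive multiple of $\xi$.** The stable space of odd self-maps of spheres is equivalent to $\Omega^\infty\Sigma^\infty\mathbb RP^\infty_+$ [BS]. Its positive homotopy groups are finite. Since $B$ is finite and simply connected, some positive multiple $R_0\xi$ is therefore stably $\mathbb Z/2$-fibre homotopy trivial. By condition 2, adding copies of $R_0\xi$ does not affect whether $\operatorname{gd}\le l$.

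We may thus replace $-(n+1)$ by $N=R-n-1$, where $R$ is a large multiple of $R_0$ divisible by an arbitrarily high power of 2. For $0\le a\le n$, the number $\binom Na$ is then as close 2-adically as we wish to $(-1)^a\binom{n+a}a$.

We take $E=N\xi\oplus E_0$. Over $\mathbb CP^n$, put $E_0=0$. Over $\mathbb HP^n$, let $E_0$ be either trivial or the sum of $\operatorname{ad}$ and a trivial bundle. In that case choose its rank to be at most 8 and such that $8\mid D$.

**The obstruction spectrum.** Assume that $l$ is odd, and write
$$l=2m+1,\qquad s-1=2t,\qquad k=dn-l-1.$$
Thus $t=D/2-m-1$, and $k$ is even. Let $B_i\subset B$ be the projective subspace of dimension $di$, and put $P_l=\mathbb RP^\infty/\mathbb RP^{l-1}$.

For $u\le\infty$, consider the bundle of spectra over $B$ whose fibre at $b$ is the suspended Thom spectrum
$$\Sigma(\mathbb RP^u)^{(E_b-s)\otimes L}\simeq\Sigma\big(\mathbb RP^{l+u}/\mathbb RP^{l-1}\big).$$
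Let $Z^u(B_i,B_{i'})$ be its spectrum of sections over $B_i$ that are trivial over $B_{i'}$. Put $Z=Z^\infty(B)$.

Fibrewise Atiyah duality identifies $Z^{s-1}(B)$ with $\Gamma(B\times\mathbb RP^{s-1};E\otimes L)$. Since $D\ge dn+2$, the map $Z^{s-1}(B)\to Z$ is an isomorphism on $\pi_0$. Let $z\in\pi_0Z$ be the image of the Euler class. Then
$$\operatorname{gd}(E)\le l\iff z=0.\tag{4.1}$$
Restriction to $B\times\mathbb RP^{s-2}$ shows similarly that
$$\operatorname{gd}(E)\le l+1\ \text{ if $z$ comes from }\ W:=\Gamma\big(B\times(\mathbb RP^{s-1},\mathbb RP^{s-2});E\otimes L\big).\tag{4.2}$$

The spectrum $Z$ has a cell of dimension $-k+dj+i$ for each $0\le j\le n$ and $i\ge0$. Suppose $u$ is odd or infinite. Filtering by the skeleta of $B$ and the odd skeleta of $\mathbb RP^u$ builds $Z^u(B_i,B_{i'})$ from even suspensions of $M$. By the Thom isomorphism, the cofibre sequences involved are short exact in homology.

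These spectra therefore have zero $Sq^1$-homology, and their $KU$-homology is concentrated in even degrees. Their homotopy groups are finite 2-groups, so they equal their completions.

**Proposition 4.1.** *The class $z$ has Adams filtration at least*
$$\alpha(n)-\max\{\alpha(j):0\le dj\le k+\operatorname{rank}E_0\}.$$

*Proof.* The bundle $L\otimes\mathbb C$ is classified by a map $\mathbb RP^{2t}\to\mathbb CP^t$, under which $V$ pulls back to $\xi\otimes_{\mathbb R}L$. Thus $z$ is the image of $e(NV)$ under a map of spectra, given by pullback and multiplication by $e(E_0\otimes L)$.

The inequality $d(N-a)\le2t$ is equivalent to $d(n-a)\le k+\operatorname{rank}E_0$. Apply Theorem 3.1 and (1.2). ∎

**Proof of Theorem B.** For $\alpha\le2$, use Whitney's theorem. Otherwise put $\lambda=\lfloor\log_2\alpha\rfloor$ and choose $l$ so that $k=2(\alpha-\lambda-2)\ge0$. The metastable inequality holds because $n\ge2^\alpha-1$.

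Since $\alpha(j)\le\log_2(j+1)$, Proposition 4.1 gives $z$ filtration at least $\alpha-\lambda=k/2+2$. By (A4), $z=0$. Hence $\mathbb CP^n$ immerses in dimension $2n+l=4n-2\alpha+2\lambda+3$. ∎

## 5. Detection by real K-theory

Put $\varepsilon=4\lceil m/2\rceil$, taken modulo 8. The group $KU_i(\Sigma P_l)$ is $\mathbb Z/2^\infty$ for even $i$ and zero for odd $i$. Its element of order two comes from the bottom cell.

The real groups are obtained from the connective calculation [D1, DM1] by inverting the Bott class:

| $i-\varepsilon \bmod 8$ | 0 | 1 | 2 | 3 | 4 | 5 | 6 | 7 |
|---|---|---|---|---|---|---|---|---|
| $KO_i(\Sigma P_l)$ | $\mathbb Z/2^\infty$ | 0 | $\mathbb Z/2$ | $\mathbb Z/2$ | $\mathbb Z/2^\infty$ | 0 | 0 | 0 |

Let $c$ denote complexification. For any spectrum, the kernel of $c$ is the image of $\eta$, and so is killed by 2. This follows from the Wood equivalence $KO\wedge C\eta\simeq KU$. The associated exact sequence and the table give the following.

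**(K)** For even $i$, the map $c$ is injective on $KO_i(\Sigma P_l)$ unless $i\equiv\varepsilon+4\pmod 8$. In that case its kernel has order two and equals $\eta^2KO_{i-2}(\Sigma P_l)$. If also $m$ is even, then $KO_{i-2}(\Sigma P_l)$ is generated by the bottom cell times a power of the Bott class.

Next we describe $KO\wedge Z$. Put $\omega=\xi-2$ if $B=\mathbb CP^n$ with $n$ even, and $\omega=0$ otherwise. The rank-zero real virtual bundle $(E-D)\otimes L$ has $w_1=0$ and $w_2=w_2(E)=w_2(\omega)$. Thus $(E-D)\otimes L+\omega$ is spin.

Let $T_i$ be the Thom spectrum of $\omega$ over $B_i$, with $T_{-1}=0$. The Thom isomorphism gives natural equivalences
$$KO\wedge Z^\infty(B_i,B_{i'})\simeq F(T_i/T_{i'},\,KO\wedge\Sigma P_l).\tag{5.1}$$

When $B=\mathbb CP^n$, $i\ge1$ and $n-i$ is odd, the action of $Sq^2$ shows that $T_i/T_{i-2}\simeq\Sigma^{2i-2}C\eta$. The Wood equivalence then gives
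$$KO_{\mathrm{odd}}\,Z^\infty(B_i,B_{i-2})=0.\tag{5.2}$$

Call $l$ *admissible* if $B=\mathbb HP^n$, or if $B=\mathbb CP^n$ and $2n\not\equiv\varepsilon+2\pmod8$. For admissible $l$ and odd $n-i$,
$$KO_1Z^\infty(B,B_i)=0=KO_1Z^\infty(B_i).\tag{5.3}$$
For $\mathbb HP^n$, this follows cell by cell from the table. For $\mathbb CP^n$, use (5.2) for the paired cells. The cells left over are the top cell and possibly the zero-cell, and the table applies to these.

**Theorem 5.1.** *There is an absolute constant $\kappa$ with the following property. Suppose that $l$ is admissible, $w\ge1$ is an integer, and $k\ge\kappa w^2$. Then $\pi_0Z\to KO_0Z$ is injective on the elements of Adams filtration at least $k/2-w$.*

*Proof.* Put $h=k/2-w$. Let $x\in\pi_0Z$ have filtration at least $h$ and zero image in $KO_0Z$.

**Step 1: compress to a small complex.** Choose an odd $p\in\{w+2,w+3\}$. For large $\kappa$, we have $p<n$. Write $Y^u=Z^u(B,B_{n-p})$ and $u_0=2w+3$.

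The sequence $Y^{u_0}\to Z\to Z/Y^{u_0}$ is short exact in homology. The quotient has zero $Sq^1$-homology, and its cells have dimension at least $-k+2w+4$. By (A2) and (A4), $x$ is the image of a class $\tilde x\in\pi_0A_hY^{u_0}$.

**Step 2: make the class $K(1)$-locally trivial.** We first show:

> $(*)$ For odd $u$, a class in $KO_iY^u$ that vanishes in $KO_iY^\infty$ already vanishes in $KO_iY^{u+8}$.

Such a class is $\partial y$ for some $y\in KO_{i+1}(Y^\infty/Y^u)$. Identify $\mathbb RP^\infty/\mathbb RP^u$ with the Thom space of $(u+1)L$. The collapse $Y^\infty/Y^u\to Y^\infty/Y^{u+8}$ is then induced by the zero section of $8L$. Under the Thom isomorphism, it acts on $KO$-homology by the Euler class $\pm8(1-L)$. So $y$ maps to $2y'$ for some $y'$.

Both $Y^{u+8}$ and $Y^\infty/Y^{u+8}$ have $KU$-homology concentrated in even degrees. Hence $c(\partial y')=0$, and therefore $2\partial y'=0$. This proves $(*)$.

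By (5.3), the map $KO_0Y^\infty\to KO_0Z$ is injective. By $(*)$, the class $\tilde x$ vanishes in $KO_0Y^{u_0+8}$.

For a finite 2-torsion spectrum $Y$, there is a natural fibre sequence [Bo]
$$L_{K(1)}Y\to KO\wedge Y\xrightarrow{\ \psi^3-1\ }KO\wedge Y.$$
The image of $\tilde x$ in $\pi_0L_{K(1)}Y^{u_0+8}$ therefore comes from $KO_1Y^{u_0+8}$. By (5.3) and $(*)$, this group maps to zero in $KO_1Y^{u_0+16}$. Thus $\tilde x$ vanishes in $\pi_0L_{K(1)}Y^{u_0+16}$.

**Step 3: remove one Moore spectrum at a time.** This is a version of the extension argument of [BHS, §13]. There is a filtration
$$0=Y_0\to Y_1\to\cdots\to Y_q=Y^{u_0+16},\qquad q=p(w+10),$$
whose cofibre sequences are short exact in homology. Its quotients are $\Sigma^{-r_i}M$, with $k-4p-u_0-16\le r_i\le k$.

Put $h_0=\lfloor k/3\rfloor$. Since $q=O(w^2)$, we can choose $\kappa$ so that, for all $i$,
$$r_i\ge25,\qquad h_0\le h,\qquad h_0\le r_i/2,\qquad h_0-3q\ge k/5+5.$$

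Suppose $x_i\in\pi_0A_fY_i$ is $K(1)$-locally trivial, where $f=h_0-3(q-i)$. By (A5a) and (A2), its image in $\pi_0A_{f-3}Y_i$ comes from a class $x'\in\pi_0A_{f-3}Y_{i-1}$.

The $K(1)$-local image of $x'$ is the boundary of a class in $\pi_1L_{K(1)}\Sigma^{-r_i}M$. By (A5b), that class lifts to $\pi_1A_{f-3}\Sigma^{-r_i}M$. Subtract the boundary of this lift from $x'$. The resulting class $x_{i-1}$ is $K(1)$-locally trivial, and it has the same image as $x_i$ in $\pi_0Y_i$.

Start with the image $x_q$ of $\tilde x$ and repeat. We find that $x$ comes from $Y_0=0$. ∎

## 6. Proof of Theorem A

Every value of $l$ used for the upper bounds below satisfies $2\alpha-4\le k\le2\alpha$. Put $w=\lceil\log_2(\alpha+3)\rceil\ge2$. By Proposition 4.1, $z$ has filtration at least $\alpha-w\ge k/2-w$.

For sufficiently large $\alpha$, both the metastable inequality and $k\ge\kappa w^2$ hold. Write $\bar x$ for the image of $x$ in $KO_0Z$. For admissible $l$, Theorem 5.1, (4.1) and (4.2) give two criteria.

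**(I)** If $\bar z=0$, then $\operatorname{gd}(E)\le l$.

**(II)** Suppose $\beta\in\pi_0Z$ comes from $W$ and has filtration at least $\alpha-2$. If $\bar z\in\{0,\bar\beta\}$, then $\operatorname{gd}(E)\le l+1$.

For (II) we use Adams's elements $\mu_{8j+1}\in\pi_{8j+1}S$. They have Adams filtration $4j+1$ and map to the generators of $KO_{8j+1}$ ([A2]; [R, §3.4]).

### 6.1. The Euler class over $\mathbb HP^n$

Here $E$ is spin and $8\mid D$. Its two real half-spin bundles are isomorphic, because $E$ has a nowhere-zero section. Denote either one by $\Delta$.

The central lift of $-1\in SO(D)$ acts with opposite signs on the half-spin representations. By [ABS], the $KO$-Euler class of $E\otimes L$ is therefore, up to a unit,
$$\Delta\cdot(1-L)\in KO^0(B\times\mathbb RP^{2t}).$$

We have $KU^0(B)=\mathbb Z[y]/(y^{n+1})$, where $y=\xi-2$. If the Chern roots of $E\otimes\mathbb C$ are $\pm x_i$, then $\operatorname{ch}(c\Delta)=2^{D/2-1}\prod\cosh(x_i/2)$. Each copy of $\xi$ contributes $1+y/4$ to the product, and $\operatorname{ad}$ contributes $1+y/2$. Hence
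$$c\Delta=2^t\sum_ib_iy^i,\qquad\sum_ib_iy^i=2^m(1+y/4)^N(1+y/2)^\chi,\tag{6.1}$$
where $\chi=1$ if $E_0$ includes $\operatorname{ad}$, and $\chi=0$ otherwise.

The ring $KO^*(B)$ is free over $KO^*$ on $1,\sigma,\dots,\sigma^n$, where $\sigma\in KO^4(B)$ complexifies to $y$ up to Bott periodicity. Write $\Delta=\sum a_i\gamma_i\sigma^i$, with $\gamma_i$ a generator of $KO^{-4i}$. Up to sign, $a_i=2^tb_i$ for even $i$, and $a_i=2^{t-1}b_i$ for odd $i$.

The Atiyah–Hirzebruch spectral sequence bounds the order of $\widetilde{KO}^{-4i}(\mathbb RP^{2t})$. There is one factor of 2 for each $j$ with $1\le j\le2t$ and $j+4i\equiv0,1,2,4\pmod8$. Since $t\equiv-m-1\pmod4$, the order divides:

- $2^t$, if $\varepsilon\equiv0$;
- $2^{t+1}$, if $\varepsilon\equiv4$ and $i$ is even;
- $2^{t-1}$, if $\varepsilon\equiv4$ and $i$ is odd.

The class $\gamma_i(1-L)$ lies in this group. We conclude:

**(E)** The $i$th term $a_i\gamma_i\sigma^i(1-L)$ of the Euler class vanishes if $v(b_i)\ge1$. It also vanishes if $v(b_i)\ge0$ and $4i\equiv\varepsilon\pmod8$.

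**Lemma 6.1.** *If $\alpha$ is large and $\alpha\equiv0,1\pmod4$, then over $\mathbb HP^n$ we have $\operatorname{gd}(-(n+1)\xi)\le4n-2\alpha+1$.*

*Proof.* Take $\chi=0$ and $m=2n-\alpha$. By (1.2), $v(b_{n-j})\ge2j-\alpha(j)$. This bound is zero for $j=0$ and positive for $j\ge1$. Also $\varepsilon\equiv4n-4\lfloor\alpha/2\rfloor\equiv4n\pmod 8$. Apply (E) and (I). ∎

### 6.2. Immersions of $\mathbb HP^n$

Take $\chi=1$ and $m=2n-\alpha-1$. To any desired 2-adic accuracy,
$$b_i=(-1)^i2^{m-2i}\left[\binom{n+i}{i}-2\binom{n+i-1}{i-1}\right].\tag{6.2}$$
The bracket vanishes for $i=n$. For $i=n-1$, it equals $\binom{2n-1}{n-1}/(2n-1)$, which has valuation $\alpha-1$. For $i=n-j$, its valuation is at least $\alpha-\alpha(j)$, by (1.2) and $\alpha(j+1)\le\alpha(j)+1$. Thus $v(b_{n-j})\ge2j-1-\alpha(j)$, and
$$v(b_{n-1})=0,\qquad v(b_i)\ge1\quad(i\ne n-1).\tag{6.3}$$

Now $\varepsilon\equiv4n-4\lfloor(\alpha+1)/2\rfloor$. So $4(n-1)\equiv\varepsilon\pmod8$ exactly when $\alpha\equiv1,2\pmod4$. In those cases, (E) and (I) give an immersion in $\mathbb R^{8n-2\alpha-1}$.

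Replacing $m$ by $m+1$ doubles every $b_i$. This gives an immersion in $\mathbb R^{8n-2\alpha+1}$ in all cases.

**The case $\alpha\equiv3\pmod4$.** Keep $m=2n-\alpha-1$. Then $m$ is even, $\varepsilon\equiv4n$, and $k=2\alpha=8j+6$ for some $j$.

The two bottom cells of $W$ have dimensions $-k$ and $4-k$. Since $\pi_4S=0$, the map $\eta$ on the upper cell lifts to a class $\tilde\eta$ of degree $5-k$ on this two-cell complex. Let $\beta\in\pi_0Z$ be the image of $\mu_{8j+1}\tilde\eta$. It has filtration at least $4j+1=\alpha-2$, and $c\bar\beta=0$.

We also have $c\bar z=0$, by (6.1), (6.3) and the relation $2^t(1-L)=0$ in $KU^0(\mathbb RP^{2t})$. Both $\bar z$ and $\bar\beta$ vanish over $B_{n-2}$, the former by (E). They therefore come from the kernel of $c$ on $KO_0Z^\infty(B,B_{n-2})$. Here we use that all these $KU$-groups are even, so that the inclusions are injective on $KU_0$.

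By (K), $c$ is injective on the contribution of the top cell of $B$. The kernel just mentioned therefore injects into the kernel of $c$ on $KO_{4n-4}(\Sigma P_l)$. By (K), the latter has order two and is generated by the image of $\bar\beta$. Hence $\bar z\in\{0,\bar\beta\}$, and (II) gives an immersion in $\mathbb R^{8n-2\alpha}$.

**Lower bounds.** We include the classical spinor argument [May, FS]. A normal bundle of rank $2m+1$ has a spinor bundle with class
$$2^m(1+y/4)^{-n-1}(1+y/2).$$
This bundle is real if $\varepsilon\equiv0$ and quaternionic if $\varepsilon\equiv4$. So the coefficient of $y^i$ is an integer, and it is even when $4i\not\equiv\varepsilon\pmod8$.

By (6.2), the coefficient of $y^{n-1}$ has valuation $m-(2n-\alpha-1)$. This excludes $\mathbb R^{8n-2\alpha-3}$ always. It excludes $\mathbb R^{8n-2\alpha-1}$ when $\alpha\equiv0,3\pmod4$.

Finally, let $\alpha\equiv2\pmod4$ and $m=2n-\alpha-1$, which is odd. A normal bundle of rank $2m$ would have zero Euler class, since $H^{2m}(B;\mathbb Z)=0$. Its two half-spin bundles would then have equal classes in $KU^0(B)$, making every coefficient above even. This excludes $\mathbb R^{8n-2\alpha-2}$ and completes the last row of Theorem A.

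### 6.3. Immersions of $\mathbb CP^n$

Take $E=N\xi$ and $m=n-\alpha$, so that $t=N-m-1$. Since $(1-\xi)^N=0$, the $KU$-Euler class of $E\otimes L$ is, up to a unit,
$$(1-\xi L)^N=\tfrac12(1+\xi)^N(1-L)=\sum_{i=0}^n2^{t+m-i}\binom Ni(\xi-1)^i(1-L).$$
For $i=n-j$, inequality (1.2) gives $m-i+v\binom Ni\ge j-\alpha(j)\ge0$. Since $2^t(1-L)=0$, we obtain $c\bar z=0$. Thus $\bar z\in\eta KO_{-1}Z$.

When $n$ is even, (5.2) shows that $KO_{-1}Z$ comes from the top cell of $B$. When $n$ is odd, the zero-cell splits off in (5.1). The corresponding component of $\bar z$ vanishes because $\pi_0\Sigma P_l=0$, and the same argument applies to the other summand. In both cases, $\bar z$ is the image of a class
$$\zeta\in\eta KO_{2n-1}(\Sigma P_l)\subset KO_0Z^\infty(B,B_{n-1}).$$

The residue $\rho=2n-\varepsilon\pmod8$ is as follows.

| $\alpha\bmod4$ | 0 | 1 | 2 | 3 |
|---|---|---|---|---|
| $n$ even | 0 | 0 | 4 | 4 |
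| $n$ odd | 6 | 2 | 2 | 6 |

**Case $\rho=0$ or $6$.** Here $l$ is admissible and $\zeta=0$. By (I), $\mathbb CP^n$ immerses in $\mathbb R^{4n-2\alpha+1}$.

**Case $\rho=2$.** Write $n=2n'+1$. Then $\alpha(n')=\alpha-1\equiv0,1\pmod4$. The stable normal bundle is the pullback of $-(n'+1)\xi$ along $\mathbb CP^n\to\mathbb HP^{n'}$. By Lemma 6.1, its geometric dimension is at most
$$4n'-2\alpha(n')+1=2n-2\alpha+1.$$
Again $\mathbb CP^n$ immerses in $\mathbb R^{4n-2\alpha+1}$.

**Case $\rho=4$, $\alpha\equiv2\pmod4$.** Here $l$ is admissible, $m$ is even, and $k=2\alpha-2=8j+2$ for some $j$. Let $\beta$ be the image of $\eta\mu_{8j+1}$ on the bottom cell of $W$. It has filtration at least $4j+2=\alpha$. By (K), $\bar z\in\{0,\bar\beta\}$. By (II), $\mathbb CP^n$ immerses in $\mathbb R^{4n-2\alpha+2}$.

**Case $\rho=4$, $\alpha\equiv3\pmod4$.** Here $m$ is odd, so replacing $l$ by $l+2$ does not change $\varepsilon$. In particular, $l+2$ is admissible. Its obstruction is the image of $z$ under the fibrewise collapse $\Sigma P_l\to\Sigma P_{l+2}$.

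By (K), $\zeta=\eta^2\zeta'$ with $\zeta'\in KO_{2n-2}(\Sigma P_l)\cong\mathbb Z/2$. The class $c\zeta'$ has order at most two. It therefore comes from the bottom cell and dies under the collapse. By (K), $c$ is injective on $KO_{2n-2}(\Sigma P_{l+2})$. Thus $\zeta'$, and hence $\zeta$, dies under the collapse. Applying (I) to $l+2$ gives an immersion in $\mathbb R^{4n-2\alpha+3}$.

Together with (1.1), these cases prove the first two rows of Theorem A. The lower bounds used hold for all $n$. For $\alpha<\alpha_0$, Whitney's theorem gives an upper bound within a constant of them. This proves the two $O(1)$ statements. ∎

**Proof of Corollary C.** Suppose first that $n=2n'+1$ with $n'$ odd. The stable normal bundle of $\mathbb RP^n$ is pulled back from that of $\mathbb CP^{n'}$. By Theorem A,
$$\operatorname{imm}(\mathbb RP^n)\le\operatorname{imm}(\mathbb CP^{n'})+1\le2n-2\alpha(n)+2.$$

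For general $n$, choose $0\le j\le3$ with $n+j\equiv3\pmod4$. Then $\alpha(n+j)=\alpha(n)+\alpha(j)$. Restricting an immersion of $\mathbb RP^{n+j}$ gives
$$\operatorname{imm}(\mathbb RP^n)\le 2n-2\alpha(n)+2+2(j-\alpha(j)).$$
The last term is 0 for $j=0,1$ and 2 for $j=2,3$. ∎
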